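# The Iosevich–Sawyer conjecture: counterexamples for d ≥ 6, and a proof for analytic hypersurfaces in ℝ⁴

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

Let $S\subset\mathbb R^d$ be a smooth hypersurface, let $0\le\psi\in C_c^\infty(S)$, and put
$$\mathcal Mf(x)=\sup_{t>0}\Big|\int_S f(x-tz)\,\psi(z)\,d\sigma(z)\Big|.$$
Iosevich and Sawyer [IS1] proved that $L^p$ boundedness for all $\psi$ requires
$$\operatorname{dist}(\cdot,H)^{-1/p}\in L^1_{\rm loc}(S)\quad\text{for every hyperplane }H\not\ni0. \tag{$I_p$}$$
They conjectured that $(I_p)$ is also sufficient when $p>2$. Call $S$ *transversal* if none of its affine tangent planes contains the origin.

**Previous results.** For transversal hypersurfaces, the predicted range of $p$ is known in these cases:

- convex hypersurfaces of finite line type [IS2], and analytic convex ones (Ikromov–Usmanov, see [IT]);
- surfaces of finite type in $\mathbb R^3$ (Ikromov–Kempe–Müller [IKM]);
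- hypersurfaces satisfying a nondegeneracy condition on the Newton polyhedron [G1];
- polynomial graphs in $\mathbb R^4$ with identically zero Gaussian curvature (Ikromov–Toshpulatov [IT]).

A related conjecture of Stein and Iosevich–Sawyer says that Fourier decay of order $\gamma\le1/2$ implies boundedness for $p>1/\gamma$. Oh [O] proved it for $\gamma=1/2$. For nondegenerate curves in $\mathbb R^d$, Gan–Oh–Shin [GOS] recently obtained the sharp range $p>d$.

**New results.** The Iosevich–Sawyer conjecture is false.

**Theorem 1.** For every $d\ge6$ there are a transversal polynomial graph $S\subset\mathbb R^d$ and an exponent $p>d-2-\frac8{d-2}\ge2$ such that $(I_p)$ holds but $\mathcal M$ is unbounded on $L^p$. There are also smooth closed examples with $\psi\equiv1$.

**Theorem 2.** Let $S$ be connected, real-analytic and not contained in a hyperplane. Let $p>2$ and assume $(I_p)$. Then $\mathcal M$ is bounded on $L^p$ in each of the following cases.

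- (a) $p>d$. Here $S$ may have any codimension.
- (b) $S$ is transversal and $(I_{p-1})$ holds.
- (c) $S$ is transversal and $p>d-1-\frac1{d-1}$.
- (d) $S$ is transversal and $d=4$.

So for transversal analytic hypersurfaces the conjecture holds in $\mathbb R^4$. In high dimensions its threshold $2$ must be replaced by a number between $d-2-o(1)$ and $d-1$. In every dimension, the exponent it predicts is wrong by at most $1$.

Fourier decay of order $\gamma\le 1/2$ for all $\psi$ implies $(I_p)$ for $p>1/\gamma$. For the same class of hypersurfaces, Theorem 2 therefore proves the Stein–Iosevich–Sawyer conjecture in $\mathbb R^4$, and in $\mathbb R^d$ when $\gamma\le\frac{d-1}{d(d-2)}$. We do not settle that conjecture in general. Nor do we decide whether $(I_p)$ suffices when $d=5$ and $2<p\le15/4$.

**Method.** We adapt Greenblatt's scheme for Sobolev smoothing [G2]. One cuts the surface into dyadic boxes on which a monomial controls the phase, and applies van der Corput's lemma in one direction on each box. The resulting $L^2$ bound is interpolated against the mass, which is controlled by sublevel set growth. We run this scheme after a resolution of singularities (compare [G3] for Fourier decay).

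**Tools.** "Monomial" means a monomial times a nonvanishing analytic function. We use the following results.

1. *Sublevel lemma.* If $|u^{(j)}|\ge A$ on an interval, then $\{|u|\le\eta\}$ has measure $\lesssim(\eta/A)^{1/j}$ there.
2. *Resolution* [H]. For an analytic germ $G\not\equiv0$ there is a proper analytic map from a manifold onto a neighbourhood of $0$, invertible off $\{G=0\}$. In suitable coordinates centred at any point, $G$ and the Jacobian are monomials.
3. *Decoupling* [BDG]. Suppose the $g_i$ have spectra in the $CK^{-j}$-neighbourhoods of consecutive $K^{-1}$-arcs of $(s,\dots,s^j)$. Then for $r\ge2$,
$$\Big\|\sum g_i\Big\|_r^r\lesssim_\epsilon K^{\epsilon+\frac12(r-j(j+1))_+}\Big(\sum\|g_i\|_r^2\Big)^{r/2}.$$
4. *O-minimality* [DM]. "Definable" means globally subanalytic. Members of a definable family have boundedly many components, definable choice holds, and definable functions of one variable have Puiseux expansions. By [CLR], volumes in a definable family have boundedly many intervals of monotonicity in each parameter.

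Put $n=d-1$. After a linear change of variables, a transversal hypersurface is locally
$$\Phi(x)=(x,1+\phi(x)),\qquad \phi(0)=0,\quad\nabla\phi(0)=0.$$
For analytic $\phi$ and small $x$,
$$D^2\phi(x)=0\ \Longrightarrow\ \nabla\phi(x)=0,\ \phi(x)=0. \tag{1}$$
Indeed, such an $x$ is joined to $0$ by a piecewise smooth path in the analytic set $\{D^2\phi=0\}$.

## 2. Proof of Theorem 1

Suppose $\mathcal M$ is bounded on $L^p$ and $\psi(\Phi(0))>0$. Then, near $0$ and uniformly over small affine functions $\ell=c+\xi\cdot x$,
$$|\{|\phi-\ell|\le\eta\}|\lesssim\eta^{1/p}. \tag{2}$$
To see this, let $f$ be the indicator of $\{|X|\le10,\ |X_d-\xi\cdot X'|\le2\eta\}$. For $X$ near $(0,3/2)$, choose $t=(X_d-\xi\cdot X')/(1+c)$. This bounds $\mathcal Mf(X)$ below by a constant times the left side of (2).

We violate (2) by placing a small sphere around each point of the moment curve. The instability we exploit is of the kind found by Varchenko [V] for nonlinear perturbations.

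Let $l$ be the largest even integer less than $d(d-4)/2$, and let $b>n$ be an integer. Use the volume-preserving coordinates $\tau=x_1$ and $u_j=x_j-x_1^j$ for $2\le j\le n$. Set
$$\phi=(|u|^2-\tau^{2b})^l+\tau^{2bl}.$$

**The condition $(I_p)$.** We have $\phi\approx(|u|^2+\tau^{2b})^l$. Hence $\phi^{-1/p}$ is integrable near $0$ when $\frac1p<\frac{d-2}{2l}+\frac1{2bl}$.

By (1), the Hessian is nonzero at every small $x\ne0$. So, apart from the tangent plane at $x=0$, every hyperplane has contact of order at most two with $S$ at every point. The sublevel lemma now gives $(I_p)$ for all $p>p_0$, where
$$p_0=\frac{2l}{d-2}\ge d-2-\frac8{d-2}\ge2.$$

**Failure of (2).** For small $r>0$, let $\sum_{j=0}^nc_jr^{2bl-j}\tau^j$ be the Taylor polynomial of degree $n$ of $\tau^{2bl}$ at $r$. Put
$$\ell_r=c_0r^{2bl}+\sum_{j=1}^nc_jr^{2bl-j}x_j.$$
For $\tau\approx r$,
$$|\phi-\ell_r|\lesssim(|u|^2-\tau^{2b})^l+r^{2bl-d}|\tau-r|^d+r^{2bl-n}|u|.$$
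Let $\kappa=r^{b-n}$. All three terms are $O(r^{2bl}\kappa)$ on the set
$$|\tau-r|\le r\kappa^{1/d},\qquad \big||u|-\tau^b\big|\le r^b\kappa^{1/l}.$$
This set has measure $\approx r^{1+(d-2)b}\kappa^{1/d+1/l}$. Letting $r\to0$ in (2) forces
$$p\ge\frac{2bl+b-n}{1+(d-2)b+(b-n)(1/d+1/l)}.$$
As $b\to\infty$, the right side tends to $(2l+1)/(d-2+\frac1d+\frac1l)$. This exceeds $p_0$ exactly when $l<d(d-4)/2$. Taking $b$ large proves the first assertion.

For example, in $\mathbb R^6$ take $\phi=(|u|^2-\tau^{58})^4+\tau^{232}$. Then $(I_p)$ holds for all $p>2$, but boundedness requires $p\ge256/127$.

For a closed example, extend a small piece of $S$ to a smooth radial graph over the sphere. Vanishing of the second fundamental form imposes $n(n+1)/2>n$ conditions. By jet transversality, a generic extension has no further flat points, so $(I_p)$ persists. ∎

## 3. A uniform estimate for curves

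We need the theorem of [GOS] uniformly over families of curves and with sharp dependence on translations. We give a direct proof. Like [GOS], it uses the refined decoupling idea of [GIOW]. The passage from cones to curves follows [PS].

Call a family of pairs $(\gamma,\psi)$ *admissible* if it is bounded in $C^\infty([0,1])$, the quantity $|\det(\gamma',\dots,\gamma^{(d)})|$ is bounded below, and the $\psi$ are supported in a common compact subset of $(0,1)$. Let $\mathcal P_\lambda$, $\lambda=1,2,4,\dots$, be Littlewood–Paley projections, with $\mathcal P_1$ the low-frequency one. Write $\langle v\rangle=1+|v|$.

**Proposition 3.** For $q>d$ there is $c>0$ such that, uniformly over each admissible family and over $v\in\mathbb R^d$,
$$\Big\|\sup_{1\le t\le2}\Big|\int \mathcal P_\lambda f(x-tv-t\gamma(s))\psi(s)\,ds\Big|\Big\|_q\lesssim\lambda^{-c}\langle v\rangle^{1/q}\|f\|_q.$$

*Proof.* Let $\mathcal H(\beta)$ be this assertion with $\lambda^\beta$ in place of $\lambda^{-c}$. Sobolev embedding in $t$ gives $\mathcal H(1/q)$, without using curvature. We show that for $\beta>0$, $\mathcal H(\beta)$ implies $\mathcal H(\beta/2-c_0)$, where $c_0=c_0(d,q)>0$. Finitely many iterations then finish the proof.

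Take $\lambda$ large and $K\approx\lambda^\epsilon$ dyadic. Constants $C$ in exponents depend only on $d$ and $q$.

**Step 1: decomposition.** Put $P(s)=\xi\cdot\gamma(s)$ and $N_r=(\sum_{j=1}^d|r^jP^{(j)}(s)|^2)^{1/2}$. Let $\chi$ be a bump equal to $1$ on $[-1,1]$. Decompose the symbol using $\chi(N_r/K)-\chi(N_{2r}/K)$, with $r$ dyadic. On the support of this factor,
$$N_r\approx K,\qquad K/\lambda\lesssim r\lesssim(K/\lambda)^{1/d}.$$
Insert also $\chi(rP'(s)/(cK))$, with $c$ a small constant. Integration by parts in $s$ shows that the error is rapidly decreasing in $\lambda$.

For fixed $\xi$, the remaining $s$-support is covered by $O(1)$ intervals of length $r$. To see this, split $[0,1]$ into $O(1)$ intervals, on each of which some $|P^{(m)}|\approx\lambda$, $m\le d$, and the lower derivatives are monotone. On the support, $r|P'|\lesssim K$ and $r^j|P^{(j)}|\gtrsim K$ for some $2\le j\le m$. Now apply the sublevel lemma.

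Localize $s$ smoothly near dyadic intervals $\theta$ of length $r$, with centres $s_\theta$. Then, successively for $j=d,\dots,1$, localize $P^{(j)}(s_\theta)$ smoothly to intervals with centre $b_j$ and length $\approx K^{-d}B_j$, where
$$B_j=|b_j|+rB_{j+1}+r^{-1},\qquad B_{d+1}=\lambda.$$
We use the same partitions for every $\theta$. There are $O(\lambda^{C\epsilon})$ choices of $(r,b)$. Fix one giving a nonzero piece, and put $W(\rho)=\max_{j\le d}B_j\rho^j$. Then $W(r)\approx K$ and $W(1)\approx\lambda$.

Let $F_\theta(x,t)$ be the corresponding piece of the average with $v=0$. We multiply it by a Schwartz function of $t$ that has compact spectrum and is at least $1$ on $[1,2]$. After removing $e^{-it\xi\cdot\gamma(s_\theta)}$, its multiplier is $r$ times a normalized bump on the chosen frequency box. Thus for any fixed large $M$,
$$|F_\theta|\lesssim u_\theta:=r\int\Big|f\Big(x-t\gamma(s_\theta)-\sum_ja_jK^dB_j^{-1}\gamma^{(j)}(s_\theta)\Big)\Big|\langle a\rangle^{-M}da.$$
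Each $\xi$ occurs for $O(1)$ intervals $\theta$. Interpolating between $L^2$ and $L^\infty$ gives
$$\sum_\theta\|F_\theta\|_{L^q(\mathbb R^{d+1})}^q\lesssim r^q\|f\|_q^q. \tag{3}$$

**Step 2: weighted decoupling.** For a dyadic interval $I$, put
$$F_I=\sum_{\theta\subset I}F_\theta,\qquad u_I=\sum_{\theta\subset I}u_\theta,\qquad J(I)=\iint|F_I|^{2q-2}u_I^{2-q}.$$
We descend from length $1$ to length $r$ in steps of ratio $K$, the last step possibly shorter. Hölder's inequality always gives $J(I)\le K^{q-1}\sum J(I')$, summed over the children $I'$ of $I$.

Call $\rho=|I|$ *pure* if $K^{d+1}r\le\rho\le K^{-d}$ and one term $B_j\rho^j$ of $W(\rho)$ exceeds the others by a factor $K^d$. All but $O_d(1)$ steps are pure.

Consider a pure step. Since $W(\rho)\gtrsim\rho^d\lambda+K\rho/r$, we have $|b_j|\approx B_j$. For a space-time frequency $(\xi,\tau)$, write $Q(s)=\tau+\xi\cdot\gamma(s)$. On the spectrum of $F_\theta$ we have $|Q(s_\theta)|\lesssim K$. Taylor's formula then gives, at the centre $s_I$ of $I$,
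$$\frac{\rho^iQ^{(i)}(s_I)}{b_j\rho^j}=\frac1{(j-i)!}\Big(\frac{s_I-s_\theta}\rho\Big)^{j-i}+O(K^{-d}),\qquad0\le i<j.$$
So the $F_{I'}$ have spectra in a cylinder over a neighbourhood of the moment curve of degree $j$.

This remains true after multiplying by band-limited bumps $\Psi_T$ adapted to a tiling by translates $T$ of the parallelepiped with edges
$$K^dW(\rho)^{-1}\rho^i\,\Gamma^{(i)}(s_I),\qquad 0\le i\le d,\qquad \Gamma=(\gamma,1).$$
Each $u_\theta$ is invariant along $\Gamma(s_\theta)$, and $\rho^i/W(\rho)\le B_i^{-1}$ for $i\ge1$. Hence each $u_{I'}$ is comparable to a constant $u_{I',T}$ on $T$, and varies at most polynomially away from $T$.

Put $\sigma=\min(1,q-d)$, and note that $(q-1-j(j+1)/2)_+\le q-j-\sigma$. Decoupling in $L^{2q-2}$, followed by Hölder's inequality, gives
$$\iint|\Psi_TF_I|^{2q-2}\lesssim K^{\epsilon+q-j-\sigma}\Big(\sum_{I'}u_{I',T}\Big)^{q-2}\sum_{I'}u_{I',T}^{2-q}\iint|\Psi_TF_{I'}|^{2q-2}.$$
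Divide by the factor in parentheses and sum over $T$. This yields
$$J(I)\lesssim K^{\epsilon+q-\sigma}\,\frac{W(\rho/K)}{W(\rho)}\sum_{I'}J(I').$$
Multiply the $O(1/\epsilon)$ steps. Since $J(\theta)\lesssim\|F_\theta\|_q^q$, (3) gives
$$J([0,1])\lesssim\lambda^{C\epsilon-1}r^\sigma\|f\|_q^q\lesssim\lambda^{C\epsilon-1-\sigma/d}\|f\|_q^q.$$

**Step 3: the supremum.** Let $F$ and $u$ denote $F_{[0,1]}$ and $u_{[0,1]}$ evaluated at $(x-tv,t)$. The weight $u$ is essentially constant on $t$-intervals of length $(\lambda\langle v\rangle)^{-1}$. Also, $(\lambda\langle v\rangle)^{-1}\partial_tF$ is a sum of terms of the same form as $F$. Sobolev embedding on these intervals gives
$$\int\sup_{1\le t\le2}|F|^{2q-2}u^{2-q}\,dx\lesssim\langle v\rangle\lambda^{C\epsilon-\sigma/d}\|f\|_q^q. \tag{4}$$

It remains to bound $u$. Because $B_j\ge rB_{j+1}$, the centred parallelepipeds with edges $K^dB_j^{-1}\gamma^{(j)}(s)$ are comparable for $s\in\theta$. Up to constants, they contain $\gamma(s)-\gamma(s_\theta)$ and a ball of radius $1/\lambda$.

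Let $f_\lambda\ge0$ be a band-limited mollification of $|f|$ at scale $1/\lambda$. For $1\le t\le2$ and a slightly larger cutoff $\tilde\psi\ge0$,
$$u\lesssim\iint f_\lambda(x-tv-t\gamma_a(s))\tilde\psi(s)\langle a\rangle^{-M}ds\,da,\qquad\gamma_a=\gamma+\sum_ja_jK^dB_j^{-1}\gamma^{(j)}.$$
For small $\epsilon$ we have $K^{d+1}/B_j\le K^{d+1}r\to0$. So the curves $\gamma_a$ with $|a|\le K$ form an admissible family, and $\mathcal H(\beta)$ applies to them. For $|a|>K$, use the trivial Sobolev bound and take $M$ large. Thus
$$\Big\|\sup_{1\le t\le2}u\Big\|_q\lesssim\lambda^\beta\langle v\rangle^{1/q}\|f\|_q.$$
Together with (4) and Hölder's inequality, this gives
$$\Big\|\sup_{1\le t\le2}|F|\Big\|_q\lesssim\lambda^{\frac{(q-2)\beta-\sigma/d}{2q-2}+C\epsilon}\langle v\rangle^{1/q}\|f\|_q.$$
Sum over $(r,b)$ and take $\epsilon$ small. ∎

For a measure $\nu\ge0$, write $\mathcal M_\nu$ for its maximal operator. Suppose $\nu$ is supported within $O(1)$ of $v$, and its $\mathcal P_\lambda$ piece over $1\le t\le2$ has $L^p$ norm at most $a_\lambda$, where $p\ge2$. Then
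$$\|\mathcal M_\nu\|_{p\to p}\lesssim\|\nu\|\langle v\rangle^{1/p}+\sum_{\lambda\ge2}a_\lambda. \tag{5}$$
For high frequencies this follows from scaling and the Littlewood–Paley inequality. The low-frequency operator has $L^\infty$ norm $O(\|\nu\|)$. Its weak $(1,1)$ norm is $O(\|\nu\|\langle v\rangle)$, by comparison with averages over dilates of the convex hull of $B(\pm v,1)$. Interpolation gives the first term.

## 4. Boxes, and proofs of Theorem 2(a) and (b)

In Lemma 4 and in part (a), $\Phi$ parametrizes $S$ near a point and $n=\dim S$ is arbitrary.

**Lemma 4.** Fix a finite list of analytic germs at $0\in\mathbb R^n$. There are finitely many analytic maps $\pi:[-2,2]^n\to\mathbb R^n$, with $\pi(0)=0$, such that the sets $\pi([0,1]^n)$ cover a neighbourhood of $0$ and each $\pi$ has these properties.

1. It is injective off the coordinate hyperplanes. Its Jacobian and the pullbacks of the nonzero listed germs are monomials.
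2. There is a basis $F_1,\dots,F_d$ of the affine functions vanishing at $\Phi(0)$ such that $F_j\Phi\pi=y^{\alpha_j}U_j(y)$. Here $0<|\alpha_1|<\dots<|\alpha_d|$, and the $U_j$ are as close to $1$ in $C^d$ as we wish.

*Proof.* First resolve the listed germs. Let $V_1$ be the space of affine functions vanishing at $\Phi(0)$.

Given $V_j$, resolve the product of a basis of $V_j$, its pairwise differences, and the current coordinates. Work at any point above the previous centre. If two functions and their difference are monomials, one of the two divides the other. So some basis element $F_j$ divides all of $V_j$. Put
$$V_{j+1}=\{F\in V_j:(F/F_j)(0)=0\}.$$

After $d$ steps, each $F_{j+1}/F_j$ is a monomial vanishing at the centre. Shrink and rescale the final chart, and normalize the $F_j$. By properness, at each stage finitely many charts centred on the fibre cover a neighbourhood of the previous centre. Finally, include all coordinate reflections. ∎

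A *box* is a set
$$B=\pi\Big(\prod_i[2^{-m_i-2},2^{-m_i+1}]\Big),\qquad m\in\mathbb N_0^n.$$
Boxes have bounded overlap, and $\sum_B|B|^\epsilon<\infty$ for every $\epsilon>0$. Each nonzero listed germ $G$ has essentially constant size $|G|_B\gtrsim|B|^C$ on $B$.

Fix a nonnegative bump $\psi_0$ supported in $(1/2,2)$ and positive on $[1,3/2]$. Let $\nu_B$ be $|B|$ times the average, over $y\in\prod[2^{-m_i-1},2^{-m_i}]$, of the measures $\psi_0(s)\,ds$ on the curves $s\mapsto\Phi\pi(sy)$. Then $\nu_B\lesssim\Phi_*(1_B\,dx)$. Up to a constant, $\sum\nu_B$ dominates surface measure near $\Phi(0)$.

The linear map $X\mapsto\big(2^{m\cdot\alpha_j}(F_j(X)-F_j(0))\big)_j$ takes these curves to $v_B+\gamma(s)$, where
$$\gamma_j(s)=2^{m\cdot\alpha_j}y^{\alpha_j}s^{|\alpha_j|}U_j(sy),\qquad (v_B)_j=-2^{m\cdot\alpha_j}F_j(0).$$
The exponents $|\alpha_j|$ are distinct and positive. So, after reparametrizing $[1/2,2]$, these $\gamma$ form an admissible family.

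**Proof of (a).** By Proposition 3 and (5),
$$\sum_B\|\mathcal M_{\nu_B}\|_{p\to p}\lesssim\sum_B|B|\langle v_B\rangle^{1/p}\lesssim1+\sum_\pi\sum_{F_j(0)\ne0}\int|F_j\Phi|^{-1/p}<\infty.\qquad∎$$

From now on $\Phi=(x,1+\phi)$ and $|\phi|^{-1/p}$ is integrable near $0$. By resolution, such integrability is an open condition on $p$. We may therefore decrease $p$ slightly, take it rational, and prove boundedness for all exponents larger than $p$.

Let $k$ be the order of $\phi$ at $0$. Integrability gives $2\le k<np$. Choose coordinates with $\partial_n^k\phi(0)\ne0$. Our list of germs consists of $x_i$, $\partial_i\phi$, and $\partial_n^j\phi$ for $0\le j\le k$.

If $F_j(0)\ne0$, then $F_j\Phi$ is either a multiple of $\phi$ or has nonzero gradient at $0$. In the latter case its size on $B$ is $\gtrsim|B|$, provided the chart is small. Hence
$$\langle v_B\rangle\lesssim\delta_B^{-1},\qquad\text{where }\delta_B:=\min(|\phi|_B,|B|).$$
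Integrability also gives $|B|\lesssim\delta_B^{1/p}$. Define
$$L_B=\sup_{H,\eta}\ \eta^{-1/2}\,|\{x\in B:\operatorname{dist}(\Phi(x),H)\le\eta\}|,$$
the supremum being over all hyperplanes $H$ and all $\eta>0$.

**Lemma 5.** Let $q\in\{d,\infty\}$ with $q>p$, and write $\frac1p=\frac\vartheta2+\frac{1-\vartheta}q$. Suppose that for all boxes near $0$ and every $\epsilon>0$,
$$L_B^\vartheta\,\big(|B|\delta_B^{-1/q}\big)^{1-\vartheta}\lesssim_\epsilon|B|^{-\epsilon}. \tag{6}$$
Then $\mathcal M$, localized near $\Phi(0)$, is bounded for all exponents larger than $p$.

*Proof.* We first claim that $|\hat\nu_B|+|\nabla\hat\nu_B|\lesssim L_B|\xi|^{-1/2}$. This is the stationary set argument of [BGZZ]. Fix $s$ in the definition of $\nu_B$, and let $V(c)$ be the mass of $\{|\xi\cdot X-c|\le1\}$. The Fourier transform is a constant multiple of $\int e^{-ic}V(c)\,dc$. By Tool 4,
$$\Big|\int e^{-ic}V(c)\,dc\Big|\le\operatorname{Var}V\lesssim\sup V\lesssim L_B|\xi|^{-1/2}.$$
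For the gradient, decompose the bounded weights $X_i$ into superlevel sets and argue in the same way.

Now take the pieces $\mathcal P_\lambda$, $\lambda\ge2$, in the rescaled coordinates. Each meets $O(|B|^{-\epsilon})$ dyadic shells in the original coordinates. By Plancherel and Sobolev embedding, its maximal operator over $1\le t\le2$ has $L^2$ norm $\lesssim L_B|B|^{-\epsilon}$.

Interpolate with Proposition 3 at a finite $q_1>d$, with $1/q_1$ close to $1/q$, keeping $\vartheta$ fixed. By (5), (6) and $\delta_B\gtrsim|B|^C$, the norm of $\mathcal M_{\nu_B}$ is $O(|B|^{-C\epsilon})$ at exponents arbitrarily close to $p$. Interpolating with the $L^\infty$ bound $O(|B|)$ gives a positive power of $|B|$ at any exponent larger than $p$. These powers are summable. ∎

Consider the sets in the definition of $L_B$. If the normal of $H$ satisfies $|\xi'|\ge|\xi_d|$, the set has measure $O(\min(\eta,|B|))$, which is harmless. So it suffices to treat the sets $\{|P|\le\eta\}$, where from now on
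$$P=\phi-\ell,\qquad \ell\text{ affine},\quad|\nabla\ell|\le1.$$

Write $P=c_0+\sum c_jF_j\Phi$. Along each ray $s\mapsto sy$ we have $P=c_0+\zeta\cdot\gamma(s)$. Comparing coefficients of $\phi$ gives $\zeta\cdot v_B=1$, so $|\zeta|\gtrsim\delta_B$. Also, each nonzero $\partial_i\phi$ is a monomial vanishing at $0$. The sublevel lemma on rays therefore gives, for all $c\in\mathbb R$ and $a>0$,
$$|B\cap\{|P|\le\eta\}|\lesssim|B|\Big(\frac\eta{\delta_B}\Big)^{1/d},\qquad|B\cap\{|\partial_i\phi-c|\le a\}|\lesssim\frac{|B|\,a}{|\partial_i\phi|_B}. \tag{7}$$

Differentiating $\phi$ along a ray shows that $|\partial_i\phi|_B\gtrsim|\phi|_B$ for some $i$. For this $i$, integration in $x_i$ shows that $\{|P|\le\eta,\ |\partial_iP|>a\}$ has measure $O(\eta/a)$. Combine this with the second estimate in (7) and optimize in $a$:
$$L_B\lesssim(|B|/|\phi|_B)^{1/2}. \tag{8}$$

**Proof of (b).** Take $q=\infty$. By (8), the left side of (6) is $\lesssim(|B|^{p-1}/|\phi|_B)^{1/p}$. This is bounded when $|\phi|^{-1/(p-1)}$ is integrable. ∎

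## 5. Proof of Theorem 2(c)

Put $g=\partial_n^2\phi$. Where $\phi g\ne0$, define
$$\rho^{-1}=\sum_{j=1}^k\Big|\frac{\partial_n^j\phi}\phi\Big|^{1/j}+\sum_{j=1}^{k-2}\Big|\frac{\partial_n^jg}g\Big|^{1/j},\qquad \eta_0=\rho^2|g|,\qquad\mu=\rho|\partial_n\phi|+\eta_0.$$
Then $\rho^k\lesssim\eta_0\le\mu\lesssim|\phi|$. The four functions $\rho,\eta_0,\mu,|\phi|$ are essentially constant on boxes. By Taylor's formula and $|\partial_n^k\phi|\approx1$, they are also essentially constant on vertical segments (those parallel to $e_n$) of length $c\rho$. Moreover, for $R\gtrsim1$,
$$|\phi(x+ze_n)-\phi(x)-z\partial_n\phi(x)|\lesssim R^k\eta_0\qquad(|z|\le R\rho). \tag{9}$$

Fix a small $r_0$. A *cell* $E$ is the set of $|x|\le Cr_0$ where the four functions lie within a factor $C$ of given numbers. We denote these numbers by $\rho,\eta_0,\mu,\delta$. The constant $C$ will be enlarged finitely many times.

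A cell meets each vertical line in a set covered by $O(1)$ intervals of length $\rho$. Indeed, at each of its points $|\partial_n^{j+1}\phi/\partial_n^j\phi|\gtrsim1/\rho$ for some $j<k$. By Weierstrass preparation, when $\rho$ is small the point is within $O(\rho)$ of one of $O(1)$ complex roots.

For $X\subset E$, put $X_R=X+[-cR\rho,cR\rho]e_n$. It follows that $|X_R|\gtrsim R|X|$. Using (9) and $|\{|\phi|\le\Delta\}|\lesssim\Delta^{1/p}$, we obtain
$$\delta+R\mu+R^k\eta_0\lesssim\Delta\lesssim1\quad\Longrightarrow\quad|E|\lesssim\Delta^{1/p}/R. \tag{10}$$

Given a box $B\subset\{|x|\le r_0\}$, choose a cell $E$ containing its vertical $c\rho$-neighbourhood. Set
$$T(P,\eta)=\{x\in E:\ |P|\le\eta,\ \rho|\partial_nP|\le\eta\}.$$
We claim that
$$L_B\lesssim1+\sup_{P,\ \eta\ge\eta_0}\eta^{-1/2}|T(P,\eta)|. \tag{11}$$
Cover each vertical section of $B$ by $O(1)$ intervals $I\subset E$ of length $c\rho$. On each, $|\partial_n^2P|\approx\eta_0/\rho^2$. If $I$ meets $\{|P|\le w\}$, then $I\subset T(P,\eta)$ for a dyadic $\eta\approx w+\eta_0+\rho\sup_I|\partial_nP|$. The proportion of $I$ on which $|P|\le w$ is $O((w/\eta)^{1/2})$ if $\eta\approx w+\eta_0$, and $O(w/\eta)$ if $\eta\gg w+\eta_0$. Summing over $\eta$ proves (11).

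By (a), we may assume $p<d$. We verify (6) with $q=d$.

Call a box *light* if $|B|\le|\phi|_B$. Light boxes satisfy (6), by (8). So suppose $B$ is not light, in which case $\delta_B\approx\delta$.

Cover $T=T(P,\eta)$ by the boxes $B'$ meeting $E$. They lie in an enlarged cell, still denoted $E$. By (8), the light ones contribute at most a constant times
$$\eta^{1/2}\sum_{B'}(|B'|/\delta)^{\epsilon}\lesssim\eta^{1/2}\delta^{-\epsilon}$$
to $|T|$, which is acceptable in (6). By (7), the others contribute $O(m|E|)$, where
$$m=\min(1,\kappa^{1/d},\eta/\mu),\qquad\kappa=\eta/\delta.$$
Their contribution to (6) is at most a constant times
$$|E|\,\delta^{-1/p}\,(m\kappa^{-1/2})^\vartheta.$$

If $m\le\kappa^{1/2}$, this is bounded, by (10) with $R=1$. Otherwise $\kappa<1$ and $\mu\le\delta\kappa^{1/2}$. Then (10) applies with $R=\kappa^{-1/k}$ and $\Delta=\delta$, and gives the bound $\kappa^{1/k+1/d-1/p}$. Since $k<(d-1)p$, the exponent is positive whenever
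$$p\ge\frac{d(d-2)}{d-1}=d-1-\frac1{d-1}.\qquad∎$$

## 6. Proof of Theorem 2(d)

### 6.1 Growth of planar sublevel sets

The next lemma is in the spirit of the root cluster analysis of Phong–Stein–Sturm [PSS].

**Lemma 6.** Let $Q_0$ be analytic near $0\in\mathbb R^2$, with $Q_0(0)=0$ and $|Q_0|^{-1/8}$ integrable. There are arbitrarily small rectangles $U$ about $0$ such that
$$|U\cap\{|Q|\le\eta\}|\le C(\eta/\eta')^{1/8}\,|U\cap\{|Q|\le C\eta'\}|.$$
This holds for all small $0<\eta\le\eta'$ and all real-analytic $Q$ sufficiently close to $Q_0$ on a fixed complex neighbourhood of $0$.

*Proof.* The order $N$ of $Q_0$ is at most $15$. After a rotation and Weierstrass preparation, we may assume $Q=\prod_{i=1}^N(y-y_i(x))$. On an interval of length $r$ centred at $y$,
$$\sup|Q(x,\cdot)|\approx\prod_i(r+|y-y_i|). \tag{12}$$
If $N\le8$, dilate each component of $\{y:|Q|\le\eta\}$ by $(\eta'/\eta)^{1/8}$ and use (12). So assume $N\ge9$.

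*Estimates on one line.* Let $d_j(x)$ be the least diameter of a set of $j$ roots, counted with multiplicity. Put
$$\Pi_j=d_j\cdots d_N,\qquad H=d_9^8\,\Pi_9=\Pi_9^9/\Pi_{10}^8.$$
Any two sets of at least nine roots intersect. Apply this to an optimal set of nine roots and its complex conjugate. We obtain a real $y_0$ whose $j$th nearest root is at distance $\approx d_j$ for every $j\ge9$. From any point, the $j$th nearest root is at distance at least $d_j/2$. Thus (12) gives
$$|\{y:|Q|\le\eta\}|\lesssim(\eta/\Pi_9)^{1/8},\qquad|\{y:|Q|\le CH\}|\gtrsim(H/\Pi_9)^{1/8}. \tag{13}$$

If $H(x)\ge\eta'$, the dilation argument still works on that line. The dilated intervals have length $O(d_9)$, so at most eight factors in (12) grow. By (13), it remains to prove
$$\int_{\{H<\eta'\}}\Pi_9^{-1/8}\,dx\lesssim\int_{\{H\approx\eta'\}}\Pi_9^{-1/8}\,dx. \tag{14}$$

*Structure of $\Pi_j$.* For $j\ge9$, $\Pi_j$ is comparable to the largest product of the distances in $N-j+1$ disjoint pairs of roots. Measuring distances from $y_0$ shows that every such product is $O(\Pi_j)$.

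For the converse, project the roots to a line, preserving their distances up to constants. Order them as $z_1\le\dots\le z_N$, and pair $z_m$ with $z_{m+j-1}$. Any $i$ of the resulting intervals share $z_9$ and together cover at least $j+i-1$ points. So one of them has length $\gtrsim d_{j+i-1}$, as required.

The products of the differences are the roots of a monic polynomial whose coefficients $a_i(x)$ are real-analytic. Hence $\Pi_j\approx A_j^{1/M}$, where $A_j=\sum a_i^{M/i}$ and $M$ is divisible by every $2i$. The analytic functions $A_j$ depend continuously on $Q$.

For $Q=Q_0$, integrability and (13) show that $\Pi_9^{-1/8}$ is integrable. So $A_9$ vanishes to order less than $8M$ at $0$, and $A_{10}\not\equiv0$. For $Q$ near $Q_0$, Weierstrass preparation shows that both are comparable, on a small fixed interval $I_0$, to products of boundedly many factors $|x-x_i|$. For $A_9$ there are fewer than $8M$ factors. Consequently, for every interval $I\subset I_0$:

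- $\int_I\Pi_9^{-1/8}\lesssim|I|\inf_I\Pi_9^{-1/8}$, by Hölder's inequality;
- $H$ is comparable to a constant on nine tenths of $I$.

*Conclusion.* For small $\eta'$, the set $\{H<\eta'\}$ has density less than $1/2$ in $I_0$. Take the maximal dyadic intervals in which its density exceeds $1/2$, and then the maximal intervals among their parents. These are disjoint and cover the set almost everywhere. In each of them the density lies in $(1/4,1/2]$. So $H\approx\eta'$ on nine tenths of each, and (14) follows. ∎

### 6.2 Reduction to a curve of hyperplanes

Let $n=3$. By (c), we may assume $2<p<8/3$. Recall that $k<3p$.

By polar coordinates, $|x|\,|\phi|^{-1/p}$ is integrable near $0$ on almost every plane through $0$. Since $p/(4-p)<2$, Hölder's inequality shows that $|\phi|^{-1/4}$ is integrable near $0$ on these planes. Fix three of them with independent normals. Lemma 6 applies to the restriction of $\phi^2$ to each. We choose $r_0$ small accordingly.

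We prove that, uniformly over cells $E$ and sets $T=T(P,\eta)$ with $\eta_0\le\eta\le1$,
$$|T|^2|E|^{p-2}\lesssim_\epsilon\eta^{1-\epsilon}. \tag{15}$$
By (11) and $\eta_0\gtrsim|B|^C$, this gives (6) with $q=\infty$ and proves the theorem.

We need a definable substitute for volume. Let $\mathfrak v(A)$ be the supremum of $r_1r_2r_3$ over triples such that
$$\exists I_1\ \forall x_1\in I_1\ \exists I_2\ \forall x_2\in I_2\ \exists I_3\ \forall x_3\in I_3:\quad x\in A,$$
where each $I_i$ is an interval of length $r_i$. In a bounded definable family, sections have boundedly many components. Integrating one variable at a time bounds $|A|$ by a constant times the measure of the set of such triples. Therefore
$$\mathfrak v(A)\le|A|\lesssim_\epsilon\mathfrak v(A)^{1-\epsilon}.$$

Suppose (15) fails. By definable choice, for some $\epsilon>0$ and all large $s$ there are $E_s$, $P_s=\phi-\ell_s$ and $T_s$, with $\eta=e^{-s}$, such that
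$$\mathfrak v(T_s)^2\,\mathfrak v(E_s)^{p-2}\ge\eta^{1-\epsilon}. \tag{16}$$
All the parameters, including these two substitute volumes, are Puiseux series in $e^{-s}$.

We must have $\ell_s\to0$. Otherwise, by (1), the limit of $P_s$ vanishes to order at most two at every point. Then $|T_s|\lesssim\eta^{1/2}$, contradicting (16).

By Gaussian elimination, $\ell_s=\sum_{i=0}^3c_i(s)L_i$ for a basis $L_i$ of the affine functions, where the nonzero coefficients satisfy $c_i\sim C_ie^{-b_is}$ with distinct $b_i>0$.

Fix a large $s_0$, put $\eta=e^{-s_0}$, and let $D(x)=\sum|c_i(s_0)L_i(x)|$. For each $x$, the set $\{s\in[s_0,s_0+1]:x\in T_s\}$ has $O(1)$ components. Fubini's theorem and dyadic pigeonholing give a set $X$, a number $a$ with $\eta\lesssim a\le c$, and a number $\Delta$, such that:

- each $x\in X$ belongs to $T_s$ for all $s$ in an interval $J_x$ of length $a$;
- $D(x)+\eta a^{-3}\approx\Delta$ on $X$;
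- $\mathfrak v(T_{s_0})\lesssim s_0^2\,a|X|$.

Both $X$ and $E_{s_0}$ lie in one enlarged cell $E$. To contradict (16), it suffices to show
$$a^2|X|^2|E|^{p-2}\lesssim\eta. \tag{17}$$
If $\Delta\ge1$, then $a\lesssim\eta^{1/3}$. As $|E|\lesssim\rho\lesssim\eta^{1/k}$ and $k<3p$, (17) follows. So assume $\Delta\le1$.

### 6.3 Proof of (17)

By Vandermonde's determinant, $\sum_{j=1}^4|\partial_s^jP_s(x)|\approx D(x)$. The fifth derivative is $O(D(x))$. Since $|P_s(x)|\le\eta$ on $J_x$ and $a$ is small, Taylor's formula gives
$$D(x)\lesssim\eta a^{-4},\qquad|\partial_s^jP_s(x)|\lesssim\eta a^{-j}\qquad(x\in X,\ s\in J_x,\ j\le4). \tag{18}$$

The coefficient $\xi(s)=\partial_3\ell_s$ satisfies $|\xi'|\approx|\xi|$. Also $\rho|\partial_3\phi(x)-\xi(s)|\lesssim\eta$ on $J_x$. Hence $\rho|\xi|+\mu\lesssim\eta/a$. Clearly $\delta\lesssim\Delta$.

Put
$$\omega=\frac{\eta}{\Delta a^3},\qquad R=(\omega/a)^{1/p}.$$
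By (18), $a\lesssim\omega\lesssim1$. Using $k<3p$, we get
$$R\eta/a\lesssim\Delta\omega^3,\qquad R^k\eta\lesssim\Delta\omega^4. \tag{19}$$
Thus (10) gives $|E|\lesssim\Delta^{1/p}/R$. We claim that also
$$|X|\lesssim\omega\Delta^{1/p}/R. \tag{20}$$
These two bounds imply (17), because $a^2\omega^2\Delta R^{-p}=\eta$.

If $\omega\gtrsim1$, then (20) follows from $X\subset E$. So let $\omega$ be small. Then $D\approx\Delta$ on $X$. By (9), (18) and (19), every $x\in X_R$ has a parameter $s\in[s_0,s_0+1]$ with
$$|\partial_s^jP_s(x)|\lesssim\Delta\omega^{4-j},\qquad0\le j\le3. \tag{21}$$

**The set $X_R$ lies near a curve.** Apply (21) with $j=1,2,3$ at a point of $X$. All $3\times3$ Vandermonde minors are nonzero, so all four terms $|c_iL_i(x)|$ must be $\approx\Delta$.

Order the exponents so that $b_0>b_1>b_2>b_3$. Then $L_i(x)=o(L_0(x))$ for $i\ge1$. Since $s_0$ is large, compactness shows that $L_1,L_2,L_3$ have a common zero within $Cr_0$ of the origin. Use these three functions as affine coordinates. After changing $c_1,c_2,c_3$ by lower-order terms and rescaling $c_0$, we may assume $L_0=1$. Define the norm
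$$\|z\|=\Delta^{-1}\sum_{i=1}^3|c_i(s_0)z_i|.$$

The linear parts of $\Delta^{-1}\partial_s^jP_s$, $j=1,2,3$, form a uniformly nondegenerate basis for this norm. Let $w(s)$ be the common zero of these three affine functions. By Cramer's rule,
$$w_i(s)\sim C_i'e^{-(b_0-b_i)s},\qquad C_i'\ne0.$$
So $\|w\|\approx\|w'\|\approx1$ and $\|w''\|\lesssim1$. Differentiating the equations for $w$ shows that the first two linear parts annihilate $w'(s)$. Hence (21) implies
$$\|x-w(s')\|\lesssim\omega^2\quad\text{for some }s'=s+O(\omega).$$

**Slicing.** The direction of $w'$ tends to the first coordinate axis. One of our three planes is transverse to that axis; let $\Lambda$ be a linear form defining it. Then
$$|\Lambda w'|\approx|w_1(s_0)|,\qquad|\Lambda z|\lesssim|w_1(s_0)|\,\|z\|.$$
So on a slice $X_R\cap\{\Lambda=t\}$, the parameters $s'$ agree to within $O(\omega^2)$, and the parameters $s$ agree to within $O(\omega)$.

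Fix a point $x^0$ of the slice, with parameter $s$, and put $\tilde\ell=\ell_s-\ell_s(x^0)$. By (21) and Taylor's formula in $s$, on the whole slice
$$|P_s|\lesssim\Delta\omega^4,\qquad|\tilde\ell|\lesssim\Delta\omega^2,\qquad|\ell_s(x^0)|\lesssim\Delta.$$

There are two cases. If the gradient of $\tilde\ell$ along the plane is at least $c\Delta^{1/2}$, the slice lies in a strip of area $O(\omega^2\Delta^{1/2})$.

Otherwise, consider on that plane the function
$$Q=P_s^2+\Delta^{-2}\tilde\ell^{\,4}.$$
It is a small perturbation of the restriction of $\phi^2$ to the parallel plane through the original origin. On the slice, $Q\lesssim\Delta^2\omega^8$. Moreover, $Q\lesssim\Delta^2$ implies $|\phi|\lesssim\Delta$. As $\Delta\approx|c_0|$ is small, Lemma 6 bounds the area of the slice by
$$C\omega\,|\{\Lambda=t\}\cap\{|\phi|\le C\Delta\}|.$$

Integrating both cases in $t$ gives
$$R|X|\lesssim|X_R|\lesssim\omega^2\Delta^{1/2}+\omega\Delta^{1/p}\lesssim\omega\Delta^{1/p}.$$
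This proves (20), and with it Theorem 2(d). ∎

## References

[BDG] J. Bourgain, C. Demeter, L. Guth, *Proof of the main conjecture in Vinogradov's mean value theorem for degrees higher than three*, Ann. of Math. 184 (2016).

[BGZZ] S. Basu, S. Guo, R. Zhang, P. Zorin-Kranich, *A stationary set method for estimating oscillatory integrals*, arXiv (2021).

[CLR] G. Comte, J.-M. Lion, J.-P. Rolin, *Nature log-analytique du volume des sous-analytiques*, Illinois J. Math. 44 (2000).

[DM] L. van den Dries, C. Miller, *Geometric categories and o-minimal structures*, Duke Math. J. 84 (1996).

[G1] M. Greenblatt, *Maximal averages over hypersurfaces and the Newton polyhedron*, J. Funct. Anal. 262 (2012).

[G2] M. Greenblatt, *$L^p$ Sobolev regularity of averaging operators over hypersurfaces and the Newton polyhedron*, arXiv:1802.03814.

[G3] M. Greenblatt, *Hyperplane integrability conditions and smoothing for Radon transforms*, arXiv:1910.09107.

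[GIOW] L. Guth, A. Iosevich, Y. Ou, H. Wang, *On Falconer's distance set problem in the plane*, Invent. Math. 219 (2020).

[GOS] S. Gan, C. Oh, J. Shin, *Sharp helical maximal estimates in all dimensions*, arXiv:2610.37250.

[H] H. Hironaka, *Resolution of singularities of an algebraic variety over a field of characteristic zero*, Ann. of Math. 79 (1964).

[IKM] I. Ikromov, M. Kempe, D. Müller, *Estimates for maximal functions associated with hypersurfaces in $\mathbb R^3$ and related problems of harmonic analysis*, Acta Math. 204 (2010).

[IS1] A. Iosevich, E. Sawyer, *Oscillatory integrals and maximal averages over homogeneous surfaces*, Duke Math. J. 82 (1996).

[IS2] A. Iosevich, E. Sawyer, *Maximal averages over surfaces*, Adv. Math. 132 (1997).

[IT] I. Ikromov, G. Toshpulatov, *Sharp estimates for the Fourier transform of surface-carried measures and maximal operators associated with hypersurfaces in $\mathbb R^4$ with vanishing Gaussian curvature*, arXiv:2602.18163.

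[O] S. Oh, *Maximal estimates for averages over degenerate hypersurfaces*, arXiv preprint.

[PS] M. Pramanik, A. Seeger, *$L^p$ regularity of averages over curves and bounds for associated maximal operators*, Amer. J. Math. 129 (2007).

[PSS] D. H. Phong, E. M. Stein, J. Sturm, *On the growth and stability of real-analytic functions*, Amer. J. Math. 121 (1999).

[V] A. N. Varchenko, *Newton polyhedra and estimation of oscillating integrals*, Funct. Anal. Appl. 10 (1976).
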